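# Homogeneous spaces near a round sphere: a dimension-free Gromov–Hausdorff gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the round spheres $S^n$, $n\ge2$, stay a universal positive Gromov–Hausdorff distance away from all finite homogeneous metric spaces. This solves Benjamini's uniform gap problem, for which the best previous bound was $c/\log^2 n$. More generally, a compact homogeneous metric space that is $\varepsilon$-close to $S^n$ maps equivariantly onto $S^n$ with distortion $O(\varepsilon)$, where the threshold for $\varepsilon$ and the implied constant do not depend on $n$. We also show that the known upper bound $\pi/4$ is not sharp, even asymptotically.

## 1. Introduction

A metric space is *homogeneous* if its isometry group is transitive. Give the unit sphere $S^n\subset\mathbb R^{n+1}$ its angular metric $\angle$, and put
$$\delta_n=\inf\{d_{GH}(X,S^n): X\text{ is a finite homogeneous metric space}\}.$$
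Regular polygons show that $\delta_1=0$.

### Previous results

Answering a question of Benjamini, Gelander [Ge] proved that $\delta_n>0$ for each $n\ge2$, and he raised the problem of the asymptotics of $\delta_n$. Benjamini's *uniform gap problem* [B, Question 1.2] asks whether $\inf_{n\ge2}\delta_n>0$. The best bounds known, from [B] (August 2026), are
$$\frac{c}{(1+\log(n+1))^2}\le\delta_n\le\frac\pi4 .$$

More is known when $X$ is an orbit of an orthogonal group inside $S^n$. Gorodski, Lange, Lytchak and Mendes [GLLM] proved that no non-transitive compact subgroup of $O(n+1)$, $n\ge2$, has an $\epsilon$-dense orbit, for a universal $\epsilon>0$. Green [Gr] proved that every orbit of a finite group is within $O(1/\sqrt{\log n})$ of a hyperplane. Sah, Sawhney and Zhao [SSZ] extended Green's theorem to subspaces of codimension up to $n/(\log n)^C$.

The isometries of an abstract space $X$ give only approximate isometries of $S^n$. The proof in [B] approximates each of them uniformly by an orthogonal map, which is where the logarithms arise. For individual approximate isometries, a loss depending on the dimension cannot be avoided [M, K].

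### New results

**Theorem 1.** There is an absolute constant $c>0$ such that
$$c\le\delta_n\le\frac\pi4-c\qquad\text{for all }n\ge2.$$

The lower bound is a special case of the following rigidity theorem, since a finite set cannot map onto $S^n$.

**Theorem 2.** There are absolute constants $\varepsilon_0,C>0$ with the following property. Let $n\ge2$, let $X$ be a compact metric space, and let $G$ be a closed transitive subgroup of $\operatorname{Isom}(X)$. Suppose that $d_{GH}(X,S^n)<\varepsilon\le\varepsilon_0$. Then there are a continuous homomorphism $\rho:G\to O(n+1)$ and a continuous surjection $p:X\to S^n$ such that
$$p(gx)=\rho(g)p(x),\qquad |\angle(p(x),p(y))-d_X(x,y)|\le C\varepsilon$$
for all $g\in G$ and $x,y\in X$.

The order of the error is optimal, because a surjection of distortion $D$ gives $d_{GH}\le D/2$. Theorem 2 also gives a sphere theorem with no curvature hypothesis.

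**Corollary 3.** A closed connected homogeneous Riemannian manifold $M$ with $d_{GH}(M,S^n)<\varepsilon_0$, $n\ge2$, is a smooth fibre bundle over $S^n$. In particular $\dim M\ge n$, and if equality holds then $M$ is diffeomorphic to $S^n$.

Indeed, an equivariant map between homogeneous spaces of a compact Lie group is a smooth fibre bundle, and $S^n$ is simply connected.

The group-theoretic part of the proof strengthens the diameter gap of [GLLM]: an orbit misses a neighbourhood of a whole subspace of proportional dimension.

**Theorem 4.** There are absolute constants $\kappa\in(0,1/4]$ and $\tau>0$ with the following property. Let $W$ be a real Euclidean space of dimension $d\ge3$. Let $G\subset O(W)$ be compact, irreducible, and not transitive on the unit sphere. Then for each unit vector $v$ there is a linear subspace $U\subset W$ with
$$\dim U>\kappa d,\qquad \operatorname{dist}(Gv,U)\ge\tau .$$

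### Method

Theorem 4 rests on the key idea of [GLLM]. A normal subgroup that is neither irreducible nor scalar gives a geometric obstruction to having dense orbits. When no such subgroup exists, the classification of finite simple groups shows that a group which is finite modulo scalars has, with one exception, at most exponential order modulo scalars. A volume count then applies. We carry out this scheme with covering numbers, which also handle connected groups.

To deduce Theorem 2, we linearize approximate isometries only in mean square, where there is no dimensional loss. This yields a genuine representation of $G$, but its dimension may exceed $n+1$ by a small proportion. By the Borsuk–Ulam theorem, an orbit nearly meets every subspace of codimension $n$. Since Theorem 4 provides subspaces of proportional dimension, it forces the representation to be transitive.

We do not compute the constants, and we do not know whether $\delta_n$ converges.

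## 2. Notation and quoted results

The letter $C$ denotes absolute constants that may change from line to line. We write $|\cdot|$ for Hilbert norms, $\|\cdot\|$ for operator norms, $S(W)$ for the unit sphere of $W$, and $P_E$ for orthogonal projection onto $E$. The uniform probability measure on a sphere is $\sigma$.

Let $\operatorname{cov}(A,r)$ be the least number of closed balls of radius $r$ needed to cover $A$. For $0<r\le1$, any subset of the unit ball of a $k$-dimensional real normed space contains an $r$-net of size at most $(3/r)^k$.

Besides textbook material, we use the following results.

**(Q1)** (Greenwald [Gw, Theorem 4.3].) For each $d\ge3$ there is $\epsilon(d)>0$ such that $\operatorname{diam}(S^{d-1}/G)\ge\epsilon(d)$ for every compact non-transitive $G\subset O(d)$.

**(Q2)** Suppose a nonabelian finite simple group $\Gamma$ has an irreducible complex projective representation of degree $l\ge2$. Then $\log|\Gamma|\le Cl$, unless $\Gamma=A_{l+1}$ with $l\ge6$ and the representation is the deleted permutation module. In all cases $\log|\Gamma|\le Cl^2$. This follows from the classification and the degree bounds of Landazuri–Seitz, Rasala and Schur; see [LS], [R] and [GLLM, §4.1 and Appendix A].

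**(Q3)** For a nonabelian finite simple group $\Gamma$, we have $|\operatorname{Aut}(\Gamma^t)|\le t!\,|\Gamma|^{2t}$. Every irreducible complex projective representation of $\Gamma^t$ is a tensor product of irreducible projective representations of the factors. See [GLLM, §4.1].

**(Q4)** For large $q$, the nontrivial irreducible complex representations of $\mathfrak{so}(q)$, $\mathfrak{su}(q)$ and $\mathfrak{sp}(q)$ of dimension at most $q^{5/2}$ are, up to duality, the defining representation $E$, the adjoint representation, and the nontrivial constituents of $\Lambda^2E$ and $\operatorname{Sym}^2E$. Apart from $E$ and its dual, they have dimension at least $q(q-1)/2$. This is a standard consequence of Weyl's dimension formula, and is the case of large characteristic in [L, Theorem 5.1].

## 3. Orbits avoid large subspaces

We deduce Theorem 4 from the following statement.

**Proposition 5.** There are absolute constants $d_0,C_0$ such that, if $G\subset O(W)$ is as in Theorem 4 and $d\ge d_0$, then some subspace $U_0\subset W$ of dimension at least $d/10$ satisfies
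$$\operatorname{cov}(Gu,r)\le C_0^{\,d}\,r^{-4d/5}\qquad(u\in U_0,\ |u|\le1,\ 0<r\le1).$$

We call such a subspace *thin*. For connected groups we need a volumetric estimate in the spirit of Szarek [Sz].

**Lemma 6.** Let $K\subset O(W)$ be a compact connected group of dimension $k$, and let $L\ge1$. Suppose every element of $K$ equals $e^Y$ for some $Y\in\operatorname{Lie}(K)$ with $\|Y\|\le L$. Then
$$\operatorname{cov}(Ku,r)\le(96L)^k\,r^{-\dim Ku}\qquad(|u|\le1,\ 0<r\le1).$$

*Proof.* Put $s=r/2$. Give $K$ the operator-norm metric and its Haar probability measure $\mu$. The exponential map is 1-Lipschitz on skew-symmetric operators. So $(3L/s)^k$ balls of radius $s$ cover $K$, and each such ball has measure at least $(s/3L)^k$.

For $\|Y\|,\|Y'\|\le1/4$, the power series gives
$$\|e^Y-e^{Y'}-(Y-Y')\|\le(e^{1/4}-1)\|Y-Y'\|,$$
and hence $\|e^Y-e^{Y'}\|\ge\frac12\|Y-Y'\|$. Let $h$ be the dimension of the stabilizer of $u$. By volume comparison, the ball of radius $1/4$ in its Lie algebra contains at least $(16s)^{-h}$ points at mutual distances greater than $4s$. The $s$-balls about their exponentials are disjoint and lie in $B=\{g\in K:|gu-u|\le s\}$. Thus $\mu(B)\ge(48L)^{-k}s^{k-h}$.

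Take a maximal family of points $g_iu$ at mutual distances greater than $2s$. It is an $r$-net in $Ku$, and the sets $g_iB$ are disjoint. So it has at most $1/\mu(B)$ elements. ∎

### Proof of Proposition 5

Throughout, $d$ exceeds a sufficiently large absolute constant.

An *invariant algebra* is a unital real subalgebra of $\operatorname{End}(W)$ that is closed under transposition and normalized by $G$. If a subgroup of $O(W)$ is normalized by $G$, then its linear span and its commutant are invariant algebras. An algebra acting irreducibly on $W$ has dimension at least $d$. For an invariant division algebra $D$, the group $D^1=D\cap O(W)$ is $\{\pm1\}$, $U(1)$ or $Sp(1)$.

When a subgroup of $O(W)$ is irreducible, $V$ will denote an irreducible constituent of its representation on $W\otimes\mathbb C$. Since $W\otimes\mathbb C$ is $V$ or $V\oplus\overline V$, the representation $V$ is faithful and $\dim_{\mathbb C}V\le d$.

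**Step 1: invariant algebras.** Let $A$ be an invariant algebra. It is semisimple.

Suppose $A$ is not simple. Then $W$ has $k\ge2$ isotypic components under $A$. The irreducible group $G$ permutes them transitively, so they have equal dimensions. Let $U_0$ be the sum of $\lfloor k/2\rfloor$ of them. Then $d/3\le\dim U_0\le d/2$, and $GU_0$ is a union of at most $2^d$ subspaces of this dimension. Hence $U_0$ is thin.

Suppose $A$ is simple. Then $W$ is isometric to a matrix space $\mathbb F^{a\times b}$, with $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, on which $A=M_a(\mathbb F)$ acts by left multiplication. Put $f=\dim_{\mathbb R}\mathbb F$. We have $\dim_{\mathbb R}Aw=fa\operatorname{rank}(w)$ and $Agw=gAw$ for $g\in G$. So $G$ preserves rank.

Assume $e=\min(a,b)\ge2$, and put $k=\max(1,\lfloor e/3\rfloor)\ge e/5$. Let $U_0$ consist of the matrices supported in the first $k$ rows if $a\le b$, and in the first $k$ columns otherwise. Then $\dim U_0\ge d/5$.

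Every matrix of rank at most $k$ and Euclidean norm at most 1 is a product $yz$, with $y\in\mathbb F^{a\times k}$, $z\in\mathbb F^{k\times b}$, $\|y\|\le1$ and $|z|\le1$. Taking $r/2$-nets for both factors, we cover these matrices by $(6/r)^{fk(a+b)}$ balls of radius $r$. If $e\ge3$, then $fk(a+b)\le2d/3$. If $e=2$, then $fk(a+b)=d/2+2f\le2d/3$. So $U_0$ is thin.

If $a=1$, then $A$ is a division algebra. If $b=1$, then $A$ is irreducible. We may therefore assume:

> $(*)$ Every invariant algebra is a division algebra or acts irreducibly on $W$.

We apply $(*)$ to the span of the identity component $G^0$.

**Step 2: $G^0$ spans a division algebra.** This step follows [GLLM, §4]. Let $D$ be a maximal invariant division algebra containing $G^0$, and put $\widehat G=D^1G$. The quotient $\widehat G/D^1$ is finite.

Let $H$ be the centralizer of $D$ in $\widehat G$, and put $Z=H\cap D^1$. Both are normal in $\widehat G$. The group $Z$ is $\{\pm1\}$ or $U(1)$, it is central in $H$, and $H/Z$ is finite. Every automorphism of the real algebra $D$ is inner, except conjugation on $\mathbb C$. Thus $[\widehat G:D^1H]\le2$, and
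$$\operatorname{cov}(Gu,r)\le2\,|H/Z|\,(3/r)^4\qquad(|u|\le1).$$
So $W$ itself is thin whenever $\log|H/Z|\le Cd$. In particular, we may assume $H\ne Z$.

Let $M/Z$ be a minimal nontrivial normal subgroup of $\widehat G/Z$ contained in $H/Z$. Then $M/Z\cong\Gamma^t$ for a finite simple group $\Gamma$.

We claim that $M$ is irreducible. Otherwise its span is a division algebra commuting with $D$. Together they generate an invariant algebra of dimension at most $16<d$. By $(*)$ and maximality, this algebra is $D$. Then $M\subset H\cap D=Z$, a contradiction.

The commutant of $M$ is therefore an invariant division algebra containing $D$, so it equals $D$. Hence the centralizer of $M$ in $H$ is $Z$. Conjugation embeds $H/Z$ in the group of automorphisms of $M$ that fix $Z$ pointwise. Those automorphisms that are also trivial on $M/Z$ correspond to homomorphisms $M/Z\to Z$, of which there are at most $|\Gamma|^t$. Thus
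$$|H/Z|\le|\Gamma|^t\,|\operatorname{Aut}(\Gamma^t)|.\tag{1}$$

Consider the representation $V$ of $M$. The elements acting as scalars form the centre of $M$, which is $Z$. So $V$ is a faithful irreducible projective representation of $\Gamma^t$.

Suppose $\Gamma$ is cyclic of prime order $\ell$. Each $x\in M\setminus Z$ is conjugate to $zx$ for some $z\in Z\setminus\{1\}$, and so has trace zero on $V$. Representatives of distinct cosets of $Z$ are thus orthogonal in $\operatorname{End}(V)$, which gives $\ell^t\le d^2$. By (1),
$$\log|H/Z|\le(t+t^2)\log\ell\le C\log^2d\le Cd.$$

Suppose $\Gamma$ is nonabelian. By (Q3), $V$ is a tensor product of $t$ nontrivial irreducible projective representations of $\Gamma$. If $l\ge2$ is the least of their degrees, then $l^t\le d$. By (1) and (Q3),
$$\log|H/Z|\le\log t!+3t\log|\Gamma|.$$
The first term is at most $C\log^2d$. If $t\ge2$, then $tl^2\le2l^t\le2d$, so the second term is at most $Cd$ by (Q2). If $t=1$, the same bound holds unless $\Gamma=A_m$ with $m\ge7$ and $V$ is projectively the deleted permutation module.

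In this remaining case, $[M,M]\cong A_m$ acts on $V$ by the deleted permutation representation, since scalars cancel in commutators. It is normalized by $G$ and does not embed in $Sp(1)$. By $(*)$ it is irreducible on $W$, so
$$W\cong\Big\{w\in\mathbb R^m:\sum_i w_i=0\Big\}.$$
We have $\operatorname{Aut}(A_m)=S_m$, and the centralizer of $A_m$ in $O(W)$ is $\{\pm1\}$. Hence $G\subset\pm S_m$. Let $U_0$ consist of the vectors of $W$ supported in the first $\lfloor m/2\rfloor$ coordinates. Its dimension lies between $d/10$ and $d/2$, and it has at most $2^m$ translates under $G$. So it is thin.

**Step 3: $G^0$ is irreducible.** Put $K_0=[G^0,G^0]$. The group $G^0$ is the product of $K_0$ and its centre, and the centre lies in the commutant of $G^0$, a division algebra. If $K_0$ spanned a division algebra, then $G^0$ would span an algebra of dimension at most $16<d$. So $K_0$ is irreducible by $(*)$.

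Let $K$ be any connected semisimple closed normal subgroup of $G$ that is irreducible on $W$, and let $s$ be its number of simple factors. Its representation $V$ is a tensor product of $s$ nontrivial irreducible representations, so $s\le\log_2d$. Let $D$ be the commutant of $K$.

The elements of $G$ acting on $\operatorname{Lie}(K)$ by inner automorphisms lie in $D^1K$. They form a subgroup of index at most $6^ss!\le C^d$, since a compact simple Lie algebra has at most six outer automorphisms. Therefore
$$\operatorname{cov}(Gu,2r)\le C^d(3/r)^4\operatorname{cov}(Ku,r)\qquad(|u|\le1).$$
It thus suffices to find such a $K$ and a subspace $U_0$ of dimension at least $d/10$ with
$$\operatorname{cov}(Ku,r)\le C^dr^{-0.79d}\qquad(u\in U_0,\ |u|\le1).\tag{2}$$

*Case (i): $\dim K_0\le d/\log d$.* Take $K=K_0$. Each element of $K$ is conjugate to $e^Y$ with $Y$ in a fundamental alcove, so that $|\alpha(Y)|\le2\pi$ for all roots $\alpha$. By irreducibility, any two weights of $V$ are joined by a chain of fewer than $d$ root steps. The weights sum to zero, counted with multiplicity. Hence $\|Y\|\le2\pi d$. Since $(192\pi d)^{d/\log d}\le C^d$, Lemma 6 gives (2) with $U_0=W$.

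*Case (ii): $\dim K_0>d/\log d$.* Some simple factor of $K_0$ has dimension greater than $d/(\log d\cdot\log_2d)$. As $d$ is large, this factor is locally isomorphic to $SO(q)$, $SU(q)$ or $Sp(q)$, with $d\le q^{5/2}$. Denote these groups by $U_{\mathbb F}(q)$, for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$ respectively, and put $f=\dim_{\mathbb R}\mathbb F$.

Let $K$ be the product of the $G$-conjugates of this factor. Since $\dim K>3$, it is irreducible by $(*)$. By (Q4), $s\le2$, and if $s=2$ then both tensor factors of $V$ are defining representations or their duals. If $s=1$, then $V$ is not the defining representation or its dual, since $K$ would then be transitive on $S(W)$. So $K$ is the image of one of the following actions:

1. $U_{\mathbb F}(q)^2$ acts on $\mathbb F^{q\times q}$ by left and right multiplication. Here $d=fq^2$.
2. $U_{\mathbb F}(q)$ acts by conjugation on its Lie algebra, or on the traceless Hermitian matrices over $\mathbb F$. Here $d=fq^2/2+O(q)$.
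3. $SU(q)$ acts by $w\mapsto gwg^{\mathsf T}$ on complex symmetric or skew-symmetric matrices. Here $d=q^2+O(q)$.

Since $\dim U_{\mathbb F}(q)=fq^2/2+O(q)$, in each case $\dim K=(1+o(1))d$.

Let $U_0$ consist of the matrices in $W$ supported in the upper left block of size $\lfloor q/2\rfloor$. Its dimension is $(1/4+o(1))d$. It is fixed pointwise by the lower right block subgroup of $K$, which also has dimension $(1/4+o(1))d$. Hence $\dim Ku\le(3/4+o(1))d$ for all $u\in U_0$.

Each element of $U_{\mathbb F}(q)$ has a logarithm in its Lie algebra whose eigenvalues on the defining representation have modulus at most $2\pi$. So Lemma 6 applies with $L=4\pi$ and gives (2). ∎

### Proof of Theorem 4

We may take $d_0\ge20$. Put $\kappa=1/d_0$.

Suppose $d<d_0$. The group $\pm G$ is not transitive, because the connected sphere is not a union of two disjoint compact orbits. By (Q1), some unit vector is at angle at least $\epsilon(d)/2$ from $\pm Gv$. The line $U$ that it spans has $\operatorname{dist}(Gv,U)\ge\sin(\epsilon(d)/2)$ and $\dim U=1>\kappa d$. Only finitely many values of $d$ occur here.

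Suppose $d\ge d_0$. Fix an absolute $r\in(0,1/5)$ with $5\sqrt2\,C_0r^{1/20}<1$, and let $U_0$ be thin. If $\operatorname{dist}(Gv,U_0)\ge r$, take $U=U_0$.

Otherwise $Gv$ lies in the $r$-neighbourhood of $Gu$ for some $u\in U_0$ with $|u|\le1$. So $Gv$ is covered by at most $C_0^dr^{-4d/5}$ balls of radius $4r$ centred in $Gv$. We now use the volume argument familiar from Kashin's theorem. Let $U$ be a uniformly random subspace of dimension $\lceil d/10\rceil$. Its codimension $k$ is at least $17d/20$. For a fixed unit vector $w$,
$$\mathbb P\big(\operatorname{dist}(w,U)\le t\big)\le\frac{\operatorname{vol}(B^{d-k}\times tB^k)}{\operatorname{vol}(B^d)}\le2^{d/2}t^k,$$
where $B^j$ is the Euclidean unit ball. For the first inequality, fix $U$, let $w$ be random, and take the cone over the event. The second holds because $B^{d-k}\times B^k\subset\sqrt2B^d$.

The probability that some centre is within $5r$ of $U$ is therefore at most $(5\sqrt2\,C_0r^{1/20})^d<1$. Hence some $U$ satisfies $\operatorname{dist}(Gv,U)\ge r$. ∎

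## 4. Proof of the rigidity theorem

### Two lemmas on approximate isometries

Let $\mathcal H$ be a real Hilbert space and let $\eta>0$. Call $F:S^k\to S(\mathcal H)$ an *$\eta$-map* if
$$|\langle F(u),F(v)\rangle-\langle u,v\rangle|\le\eta\qquad(u,v\in S^k).$$
We do not assume that $F$ is continuous.

The first lemma is an averaged rigidity estimate, in the spirit of John [J]. Its proof uses the standard comparison of Gaussian noise stability with first-degree Hermite weight.

**Lemma 7.** Let $F:S^{N-1}\to S(\mathcal H)$ be a Borel $\eta$-map with finite image, where $\dim\mathcal H\ge N$. Then there is a linear isometry $J:\mathbb R^N\to\mathcal H$ with
$$\int|F(u)-Ju|^2\,d\sigma(u)\le6\eta .$$

*Proof.* Extend $F$ by $F(tu)=tF(u)$ for $t\ge0$. Then $|\langle F(x),F(y)\rangle-\langle x,y\rangle|\le\eta|x||y|$.

Let $\xi$ be a standard Gaussian vector in $\mathbb R^N$, and define $T:\mathbb R^N\to\mathcal H$ by $Te=\mathbb E[\langle\xi,e\rangle F(\xi)]$. By singular value decomposition, there are an orthonormal basis $(e_i)$, numbers $s_i\ge0$, and a linear isometry $J$ with $Te_i=s_iJe_i$.

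In these coordinates, expand $F=\sum_\alpha c_\alpha h_\alpha$ in orthonormal Hermite polynomials, with $c_\alpha\in\mathcal H$. The coefficients of degree one are the vectors $Te_i$, and $\sum|c_\alpha|^2=\mathbb E|\xi|^2=N$. Put
$$I=\{i:s_i<1\},\qquad\Delta=\sum_{i\in I}(1-s_i^2).$$
Then $\sum_{|\alpha|\ne1}|c_\alpha|^2=N-\sum_i s_i^2\le\Delta$.

Set $a_i=1/2$ for $i\in I$ and $a_i=0$ otherwise. Let $\xi_i'=a_i\xi_i+\sqrt{1-a_i^2}\,\zeta_i$, where $\zeta$ is an independent standard Gaussian vector. Mehler's identity gives $\mathbb E[h_\alpha(\xi)h_\beta(\pm\xi')]=\delta_{\alpha\beta}(\pm a)^\alpha$. Therefore
$$\tfrac12\,\mathbb E\langle F(\xi),F(\xi')-F(-\xi')\rangle=\sum_{|\alpha|\text{ odd}}|c_\alpha|^2a^\alpha\le\frac12\sum_{i\in I}s_i^2+\frac\Delta8 .$$
The left side is at least $\mathbb E\langle\xi,\xi'\rangle-\eta\,\mathbb E|\xi||\xi'|\ge|I|/2-\eta N$. Hence $\Delta\le8\eta N/3$. Finally,
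$$N\int|F-J|^2\,d\sigma=\mathbb E|F(\xi)-J\xi|^2=2\sum_i(1-s_i)\le2\Delta\le6\eta N.\qquad∎$$

**Lemma 8.** Let $F:S^k\to S(\mathcal H)$ be an $\eta$-map, and let $E\subset\mathcal H$ be a subspace of dimension at most $k$. Then $|P_EF(u)|^2\le3\eta$ for some $u\in S^k$.

*Proof.* For either choice of sign, $|F(u)\pm F(v)|^2\le|u\pm v|^2+2\eta$. Take a finite continuous partition of unity $(\chi_i)$ on $S^k$ subordinate to Euclidean balls of radius $\sqrt\eta$ with centres $u_i\in S^k$. The map
$$\widetilde F(u)=\tfrac12\sum_i\big(\chi_i(u)-\chi_i(-u)\big)F(u_i)$$
is continuous and odd. Its value at $u$ is a convex combination of vectors $\pm F(u_i)$, each within $\sqrt{3\eta}$ of $F(u)$. So $|\widetilde F(u)-F(u)|\le\sqrt{3\eta}$. By the Borsuk–Ulam theorem, $P_E\widetilde F$ has a zero. ∎

### Proof of Theorem 2

Put $N=n+1$, and let $\kappa,\tau$ be as in Theorem 4. All smallness conditions on $\varepsilon_0$ below depend only on $\kappa$ and $\tau$.

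Recall that $2d_{GH}$ is the infimum of the distortions of correspondences. Choose a correspondence $R\subset X\times S^n$ of distortion less than $2\varepsilon$. Replace it by a neighbourhood small enough to preserve this inequality. Using fine finite Borel partitions, we may then choose Borel maps $\varphi:X\to S^n$ and $\psi:S^n\to X$ with finite images such that $(x,\varphi(x))\in R$ and $(\psi(u),u)\in R$ for all $x,u$. We have
$$|\cos d_X(x,y)-\langle u,v\rangle|\le2\varepsilon\qquad\text{for }(x,u),(y,v)\in R.\tag{3}$$

**Step 1: an equivariant map to Hilbert space.** The group $G$ is compact. Let $\mathcal H=L^2(G;\mathbb R^N)$, with respect to Haar probability measure, and let $G$ act on $\mathcal H$ by right translations. Define
$$\Phi:X\to S(\mathcal H),\qquad\Phi(x)(g)=\varphi(gx).$$
This map is equivariant. It is continuous, because the representation is strongly continuous and $X$ is a quotient of $G$.

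By (3), $\langle\Phi(x),\Phi(y)\rangle=\int\langle\varphi(gx),\varphi(gy)\rangle\,dg$ is within $2\varepsilon$ of $\cos d_X(x,y)$. Hence
$$|\langle\Phi(x),\Phi(y)\rangle-\langle u,v\rangle|\le4\varepsilon\qquad\text{for }(x,u),(y,v)\in R.\tag{4}$$
In particular, $F=\Phi\circ\psi$ is a $4\varepsilon$-map.

**Step 2: an invariant subspace of nearly the right dimension.** By Lemma 7, there is a linear isometry $J:\mathbb R^N\to\mathcal H$ with $\int|F-J|^2\,d\sigma\le24\varepsilon$.

Fix $g\in G$. By (3), $f_g(u)=\varphi(g\psi(u))$ is a $4\varepsilon$-map from $S^n$ to itself. Lemma 7 gives $O_g\in O(N)$ with $\int|f_g-O_g|^2\,d\sigma\le24\varepsilon$. Applying (4) to the pairs $(g\psi(u),f_g(u))$ and $(\psi(O_gu),O_gu)$, we get
$$|gF(u)-F(O_gu)|^2\le|f_g(u)-O_gu|^2+8\varepsilon.$$
Since $O_g$ preserves $\sigma$, the triangle inequality in $L^2(\sigma)$ yields
$$\int|gF(u)-JO_gu|^2\,d\sigma(u)\le\big(\sqrt{32\varepsilon}+\sqrt{24\varepsilon}\big)^2\le121\varepsilon.$$
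Let $P$ be the orthogonal projection onto $J\mathbb R^N$. It follows that
$$\int|PgF(u)|^2\,d\sigma(u)\ge1-121\varepsilon\qquad\text{for every }g\in G.\tag{5}$$

The operator $Q=\int_Gg^{-1}Pg\,dg$ commutes with $G$, satisfies $0\le Q\le1$, and has trace $N$. By transitivity, $\langle Q\Phi(x),\Phi(x)\rangle$ does not depend on $x$. Taking $x=\psi(u)$, averaging over $u$ and using (5), we see that its value is at least $1-121\varepsilon$.

Let $W_0$ be the sum of the eigenspaces of $Q$ with eigenvalue at least $1-\kappa$. It is $G$-invariant, and
$$\dim W_0\le\frac N{1-\kappa}\le2n,\qquad\operatorname{dist}(\Phi(x),W_0)^2\le\frac{121\varepsilon}\kappa\quad(x\in X).\tag{6}$$
Here we used $\kappa\le1/4$ and $n\ge2$.

**Step 3: an irreducible summand.** Let $E\subset\mathcal H$ be an invariant subspace of dimension at most $n$. Then $|P_E\Phi(x)|$ does not depend on $x$, so Lemma 8 applied to $F$ gives
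$$|P_E\Phi(x)|^2\le12\varepsilon\qquad(x\in X).\tag{7}$$

Decompose $W_0$ orthogonally into irreducible summands, and suppose all have dimension at most $n$. Merge summands as long as the merged dimension is at most $n$. At the end, any two pieces have total dimension greater than $n$, so at most three pieces remain. Then (6) and (7) give $1\le36\varepsilon+121\varepsilon/\kappa$, which is false for small $\varepsilon_0$.

So some irreducible summand $W$ has dimension $d$ with
$$N\le d\le N/(1-\kappa).\tag{8}$$
Its orthogonal complement in $W_0$ has dimension at most $n$. By (6) and (7), the number $\beta=\operatorname{dist}(\Phi(x),W)^2$, which does not depend on $x$, satisfies
$$\beta\le(12+121/\kappa)\,\varepsilon\le1/2.$$

Define the continuous equivariant map
$$p:X\to S(W),\qquad p(x)=\frac{P_W\Phi(x)}{\sqrt{1-\beta}}.$$
The inner products $\langle p(x),p(y)\rangle$ and $\langle\Phi(x),\Phi(y)\rangle$ differ by at most $2\beta$. With $\eta=4\varepsilon+2\beta\le C\varepsilon$, inequality (4) gives
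$$|\langle p(x),p(y)\rangle-\langle u,v\rangle|\le\eta\qquad\text{for }(x,u),(y,v)\in R.\tag{9}$$

**Step 4: transitivity and dimension.** Let $U\subset W$ be any subspace with $\dim U>\kappa d$. By (8), its orthogonal complement $E$ in $W$ has dimension less than $N$, hence at most $n$. Lemma 8, applied to $F$ and $E$, gives
$$\operatorname{dist}(p(X),U)^2\le\frac{12\varepsilon}{1-\beta}\le24\varepsilon<\tau^2 .$$
The set $p(X)$ is a single orbit, and $d\ge3$. By Theorem 4, the image of $G$ in $O(W)$ must be transitive on $S(W)$. So $p$ is surjective.

Choose any right inverse $q$ of $p$. By (9), $\varphi\circ q:S(W)\to S^n$ is an $\eta$-map. If $d>N$, then Lemma 8 with $E=\mathbb R^N$ gives $1\le3\eta$, which is false for small $\varepsilon_0$. Hence $d=N$. Identifying $W$ with $\mathbb R^{n+1}$ defines $\rho$.

**Step 5: distortion.** Fix $(x,u),(y,v)\in R$. For each $(z,w)\in R$, inequality (9) gives
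$$|\langle p(x)\pm p(y),p(z)\rangle-\langle u\pm v,w\rangle|\le2\eta.$$
As $(z,w)$ ranges over $R$, each of $p(z)$ and $w$ ranges over the whole unit sphere. Taking suprema, we get
$$\big|\,|p(x)\pm p(y)|-|u\pm v|\,\big|\le2\eta.$$
Unit vectors $a,b$ at angle $\theta$ satisfy $(|a+b|,|a-b|)=2(\cos\frac\theta2,\sin\frac\theta2)$. It follows that $|\angle(p(x),p(y))-\angle(u,v)|\le5\eta$, and so
$$|\angle(p(x),p(y))-d_X(x,y)|\le5\eta+2\varepsilon\le C\varepsilon.\qquad∎$$

In particular, $\delta_n\ge\varepsilon_0$ for all $n\ge2$. This is the lower bound in Theorem 1.

## 5. The upper bound in Theorem 1

Write $h$ for the Hamming distance on $\{\pm1\}^m$.

**Lemma 9.** There is an absolute $\eta\in(0,1/20]$ with the following property. For each $n\ge2$ there are an integer $m$ and an odd surjection $f:S^n\to\{\pm1\}^m$ such that
$$\angle(u,v)\le\eta\quad\Longrightarrow\quad h(f(u),f(v))<m/2 .$$

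*Proof.* We start with random hyperplane rounding. Take a centrally symmetric $1/20$-net $\mathcal N\subset S^n$ of size at most $C^{n+1}$, and an odd map $\nu:S^n\to\mathcal N$ that moves points by angle at most $1/20$.

Choose $m=b(n+1)$ independent uniformly random linear hyperplanes, where $b$ is a large absolute integer. Almost surely they miss $\mathcal N$. Each hyperplane separates two given points at angle at most $3/20$ with probability less than $1/20$. By Hoeffding's inequality, more than $m/10$ of the hyperplanes do so with probability at most $e^{-m/200}$. For large $b$, a union bound lets us avoid this event for all such pairs in $\mathcal N$.

Let $f_0(u)$ be the sign vector of $\nu(u)$ with respect to these hyperplanes. Then $f_0$ is odd, and $h(f_0(u),f_0(v))\le m/10$ whenever $\angle(u,v)\le1/20$.

We now modify $f_0$ to make it surjective. Put $r=4^{-b}/3$. A cap of angular radius $3r$ has measure at most $(3r)^n$. So a maximal centrally symmetric $3r$-separated set has at least $(3r)^{-n}\ge2^m$ points. Choose distinct points $z_x$ in such a set, indexed by $x\in\{\pm1\}^m$, with $z_{-x}=-z_x$. Put
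$$\lambda(u)=\max\Big(0,\ 1-\frac1r\min_x\angle(u,z_x)\Big).$$

If $\lambda(u)=0$, let $f(u)=f_0(u)$. Otherwise there is a unique $x$ with $\angle(u,z_x)<r$. In that case, obtain $f(u)$ from $f_0(u)$ by replacing its first $\lfloor m\lambda(u)\rfloor$ coordinates with those of $x$. Then $f$ is odd and $f(z_x)=x$.

Let $\eta=r/10$, and suppose $\angle(u,v)\le\eta$. Then $|\lambda(u)-\lambda(v)|\le1/10$. If both values are positive, they come from the same $z_x$. Hence
$$h(f(u),f(v))\le m/10+(m/10+1)<m/2.\qquad∎$$

Partition $S^n$ into sets $P_1,\dots,P_k$ of diameter at most 1, and let $X=\{\pm1\}^m\times\{1,\dots,k\}$. For distinct points of $X$, define
$$d_X\big((x,i),(y,j)\big)=\begin{cases}(\pi-\eta)/2,&h(x,y)<m/2,\\(\pi+\eta)/2,&h(x,y)\ge m/2.\end{cases}$$
This is a metric, since the two values differ by a factor less than 2. Sign changes and permutations of $\{1,\dots,k\}$ act transitively by isometries.

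Relate each $u\in P_i$ to $(f(u),i)$. Relate each point $(x,i)$ that is not used in this way to a single point of $f^{-1}(x)$. This gives a correspondence. Suppose $u$ is related to $(x,i)$ and $v$ to $(y,j)$, so that $f(u)=x$ and $f(v)=y$.

- If the two points of $X$ coincide, then $\angle(u,v)\le1$.
- If $h(x,y)\ge m/2$, then $\angle(u,v)\in[\eta,\pi]$ by Lemma 9.
- If the points are distinct and $h(x,y)<m/2$, then $h(f(u),f(-v))>m/2$. So $\angle(u,v)\in[0,\pi-\eta]$.

In the last two cases, the distance in $X$ is the midpoint of the stated interval. The distortion is therefore at most $(\pi-\eta)/2$, and
$$\delta_n\le\frac\pi4-\frac\eta4\qquad(n\ge2).$$
This completes the proof of Theorem 1. ∎
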